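# Multiplicities in finite symmetric spaces of all simple types

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the multiplicity of every irreducible character in the permutation character of a finite symmetric space. We do this in good odd characteristic for every simple root system, involution and rational form, for the groups specified in Theorems A and B. Outside one family of orthogonal Grassmannians, we prove that the permutation character is uniform. For that family uniformity fails, and we recover the character from its uniform projection by Pan's method of positivity and transversal cells.

## 1. Introduction

Let $G$ be a connected reductive group over $\mathbb F_q$, with $q$ odd and Frobenius map $F$. Let $\theta$ be an involution commuting with $F$, and let $K$ be an $F$-stable subgroup with $(G^\theta)^\circ\subset K\subset G^\theta$. The basic problem on finite symmetric spaces (see the introduction of [He]) is to compute
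$$\langle\chi,\operatorname{Ind}_{K^F}^{G^F}1\rangle\qquad\text{for all }\chi\in\operatorname{Irr}(G^F).$$

### Previous results

Lusztig [L5, Theorem 3.3] computed the scalar products with Deligne–Lusztig characters. Put $\sigma(H)=(-1)^{\mathbb F_q\text{-rank}(H)}$. For $x\in G^F/K^F$, let $\theta_x$ and $K_x$ be the conjugates of $\theta$ and $K$, and let $L_x=C_G((T\cap K_x)^\circ)$. Then
$$\langle R_T^\lambda,\operatorname{Ind}_{K^F}^{G^F}1\rangle=\sum_x\sigma(T)\sigma(L_x).\tag{1}$$
The sum runs over the $T^F$-orbits of those $x$ for which $\theta_x(T)=T$ and
$$\lambda(h)=\sigma(L_x)\,\sigma(C_{L_x}(h)^\circ)\quad\text{for all }h\in(T\cap K_x)^F.$$

A class function is *uniform* if it lies in the span of the $R_T^\lambda$. Formula (1) gives only the uniform projection of the permutation character. Individual multiplicities were known in the following cases.

* General linear and unitary groups, where every class function is uniform: Bannai–Kawanaka–Song [BKS] and Henderson [He].
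* The pairs $(G(\mathbb F_{q^2}),G(\mathbb F_q))$ with connected centre: Lusztig [L6], after Kawanaka [Ka].
* Unipotent characters for $\mathrm{Sp}_{4n}(q)/\mathrm{Sp}_{2n}(q^2)$: Zhang [Zh], using cells and a multiplicity-one theorem.
* Particular spaces of small rank, such as $F_4(q)/B_4(q)$ [La].

For general groups, Dagan [Da] recently proved necessary conditions for a multiplicity to be nonzero. To my knowledge the multiplicities themselves were not known in general.

### New results

**Theorem A.** Let $G$ be simple and adjoint, in good odd characteristic, and let $K=(G^\theta)^\circ$. Assume that $(G,K)$ is not of type $(\mathrm{SO}_N,\mathrm{SO}_a\times \mathrm{SO}_{N-a})$ with $a$ even and $N\ge9$. Then $\pi=\operatorname{Ind}_{K^F}^{G^F}1$ is uniform. Hence, for every $\chi\in\operatorname{Irr}(G^F)$,
$$\langle\chi,\pi\rangle=\sum_{(T,\lambda)/G^F}\frac{\langle\chi,R_T^\lambda\rangle\,\langle R_T^\lambda,\pi\rangle}{\langle R_T^\lambda,R_T^\lambda\rangle}.\tag{2}$$

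Every term of (2) is known, by (1) and [L1, 4.23]. The excluded pairs are treated as follows.

**Theorem B.** Let $G=\mathrm{SO}_N$ with $N\geq5$, and let $a$ be even with $0<a<N$. Let $K\subset G$ be any $F$-stable conjugate of $\mathrm S(\mathrm O_a\times \mathrm O_{N-a})$ or of $\mathrm{SO}_a\times\mathrm{SO}_{N-a}$. The multiplicity of every irreducible character in $\operatorname{Ind}_{K^F}^{G^F}1$ is given by Theorem 5.3 and Propositions 6.1 and 6.2.

If $\theta$ is inner and $K$ is connected, the rational points of the simply connected cover act transitively on $G^F/K^F$. So these theorems also cover every inner involution of a simply connected simple group.

For classical groups we express the answers as coefficients of explicit symmetric functions. Section 7 gives closed formulas for unipotent characters. For example, **every unipotent representation of $\mathrm{Sp}_{2n}(q)$ has exactly one $\mathrm U_n(q)$-fixed vector up to scalars.**

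We do not treat bad primes for exceptional groups, or combinations of isogeny type and $K$ other than those stated.

### Method

Pan [Pan] determined the unipotent Howe correspondence from its uniform projection, developing a technique he credits to Kable and Sanat. The sum over a Lusztig cell is uniform, so its total multiplicity is computable. If that total is zero, every multiplicity in the cell vanishes. A second system of cells, meeting the first in single characters, then isolates the remaining multiplicities.

We prove that, in each family, the characters occurring on orthogonal Grassmannians lie in a single cell. This makes Pan's argument applicable. Theorem A, proved by a separate geometric argument, shows that in all other cases the uniform projection loses nothing.

## 2. Uniformity

Let $s\in G$ be semisimple, $C=C_G(s)^\circ$, $u\in C$ unipotent, and $A=\pi_0(C_C(u))$. Call $\psi\in\operatorname{Irr}(A)$ *Springer* if it occurs in the ordinary Springer correspondence of $C$.

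Say that a $G$-variety $X$ has *Springer type* if, for all $s$ and $u$, every constituent of the $A$-module $H_c^*(X^{su})$ is Springer. This condition does not involve $F$. If the centre acts trivially, the condition is the same for $G$ and its adjoint group.

**Lemma 2.1.** Let $X$ be defined over $\mathbb F_q$ and of Springer type. Then the permutation character of $X^F$ is uniform. More generally, so is any class function $f$ with $f(su)=|(Y_s^u)^F|$, where each $Y_s$ is an $F$-stable union of connected components of $X^s$.

*Proof.* Let $s\in T^F$. By the Deligne–Lusztig character formula, $\sum_\lambda\lambda(s)^{-1}R_T^\lambda$ is supported on elements whose semisimple part is $G^F$-conjugate to $s$. At $su$ it is a nonzero constant times the $C_G(s)^F$-average of the Green function $Q_T^C$. It therefore suffices to show that each function $u\mapsto f(su)$ is a combination of Green functions of $C$.

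These Green functions span the same space as the characteristic functions of the $F$-stable Springer local systems on unipotent classes ([L3, §24], [Sh]; see [GM, §§2.7–2.8]).

Let $u_a$ be the twist of $u\in C^F$ by $a\in A$. Then $f(su_a)$ is the alternating trace of $aF$ on $H_c^*(Y_s^u)$, which is a summand of $H_c^*(X^{su})$. As a function of $a$, this trace is a combination of twisted characters of $F$-stable constituents. These are the required characteristic functions. ∎

### Classical groups

Let $V$ be a symplectic or orthogonal space of dimension $N$, and let $G=\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$. For $c\in\mathbb F_q^\times$ and $\eta=\pm1$, put
$$\mathcal X=\{J\in \mathrm{End}(V):J^2=c,\ J^*=\eta J\},$$
where $J^*$ is the adjoint. The group $G$ acts by conjugation. If $\eta=-1$, the components of $\mathcal X$ are of the form $G/\mathrm{GL}_{N/2}$. If $\eta=1$, they are the Grassmannians of nondegenerate subspaces.

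**Proposition 2.2.** The variety $\mathcal X$ has Springer type.

*Proof.* Let $Z$ be the centralizer of $su$ in the full isometry group, and let $U$ be its unipotent radical. The group $Z$ has finitely many orbits on $\mathcal X^{su}$, because the stabilizer of $J$ has finitely many conjugacy classes with given eigenvalues.

Fix an eigenspace of $s$ with eigenvalue $1$ or $-1$. Let $m_i$ be the number of Jordan blocks of $u$ of size $i$ on it. This eigenspace contributes factors $\mathrm O_{m_i}$ to $Z/U$, with $i$ even in the symplectic case and odd in the orthogonal case. All factors not of this form are connected. Let $a_i$ generate $\pi_0(\mathrm O_{m_i})$.

Let $J\in\mathcal X^{su}$. The two eigenspaces of $J$ are either orthogonal complements or dual Lagrangians. Hence our eigenspace of $s$ has an orthogonal decomposition $\bigoplus V_i$, stable under $J$ and $u$, such that $u$ has only blocks of size $i$ on $V_i$.

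The isometry equal to $-1$ on $V_i$ and $1$ on $V_i^\perp$ fixes $J$ and is central in $Z/U$. It therefore acts trivially on $Z/UZ_J$. The map $Z/Z_J\to Z/UZ_J$ has affine spaces as fibres, so this isometry acts trivially on $H_c^*(Z/Z_J)$. When $m_i$ is odd, it represents $a_i$.

Thus every constituent of $H_c^*(\mathcal X^{su})$ is trivial on all $a_i$ with $m_i$ odd. In the generalized Springer correspondence [L2, §§11–13], changing the value on $a_i$ interchanges the rows along an interval of length $m_i$ in the symbol. An interval of even length does not change the defect. So these constituents lie in the same series as the trivial character, and are Springer. ∎

### Exceptional groups

We use three facts about the generalized Springer correspondence in good odd characteristic [L2].

1. The central character is constant on each series.
2. Adjoint groups of types $A_n$, $B_2$, $B_3$, $C_3$, $D_4,\dots,D_7$, $E_6$, $E_7$ have only Springer pairs.
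3. Adjoint groups of types $G_2,F_4,E_8,B_4,D_8$ each have exactly one other pair $(u,\psi)$, with $u$ distinguished. For $G_2,F_4,E_8$, the character $\psi$ is the sign of $A=S_3,S_4,S_5$. For $B_4$ and $D_8$, the Jordan type is $(5,3,1)$ or $(7,5,3,1)$, and $\psi(a_ia_{i+2})=-1$.

**Proposition 2.3.** Let $G$ be adjoint, of exceptional type or of type $B_3$ or $D_4$, in good characteristic. Then $X=G/(G^\theta)^\circ$ has Springer type.

*Proof.* Let $\psi$ be a non-Springer constituent of $H_c^*(X^{su})$. Since $s$ acts trivially on $X^{su}$, it acts trivially on $\psi$. We first show that all of $Z(C)$ does.

Let $M\subset C$ be the Levi subgroup carrying the cuspidal support of $\psi$, and put $L=C_G(Z(M)^\circ)$. Then $M=C_L(s)^\circ$. Since $G$ is adjoint, $Z(L)$ is connected and equals $Z(M)^\circ$. So $s$ is isolated in $L_{\rm ad}$.

A factor of type $A$ in $L_{\rm ad}$ would give a factor $\mathrm{PGL}_k$ of $M/Z(L)$, and this has no cuspidal pair. A Levi subgroup of a simple group has at most one factor of another type. Hence $L_{\rm ad}$ is simple.

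An isolated element of a simple adjoint group generates the centre of its connected centralizer, by the Borel–de Siebenthal description (see [Bo]). Thus $s$ generates $Z(M)/Z(M)^\circ$. By fact 1, $Z(C)\subset Z(M)$ acts trivially on $\psi$.

So $\psi$ comes from $C_{\rm ad}$. By facts 2 and 3, one of the following holds:

* $C=G$ has type $G_2$, $F_4$ or $E_8$;
* $C=\mathrm{Spin}_9\subset F_4$;
* $C$ is the half-spin group of type $D_8$ in $E_8$.

In each case $G$ is also simply connected, $X$ is a class of involutions, and $C_C(u)^\circ$ is unipotent. Therefore $X^{su}$ is a finite union of classes of involutions $x\in C_C(u)$. Each class is a disjoint union of affine spaces indexed by $A/C_A(\bar x)$. Hence $\psi$ is trivial on some $C_A(\bar x)$.

In the first case this is impossible, because the centralizer of an involution in a symmetric group contains a transposition.

In the other two cases, lift $x$ to $\tilde x$ in the spin group. Its image in $\mathrm{SO}_9$ or $\mathrm{SO}_{16}$ is semisimple and centralizes $u$. So it acts by $\pm1$ on the blocks of a suitable Jordan decomposition. Thus $\tilde x^2$ is trivial both in $C$ and in the orthogonal group, which forces $\tilde x^2=1$.

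The $(-1)$-eigenspace therefore has dimension divisible by $4$. Either $x$ is central in $C$, or it is $-1$ on the blocks of sizes $\{1,3\}$, $\{3,5\}$, $\{5,7\}$ or $\{1,7\}$. In the first situation $C_A(\bar x)=A$, and in the second $\psi(\bar x)=-1$. Both are contradictions. ∎

*Proof of Theorem A.* In adjoint type $A$ all class functions are uniform. In every other case, either Proposition 2.3 applies or $G/K$ is geometrically a component of some $\mathcal X$. For $a$ and $N-a$ both odd, this uses $\mathrm S(\mathrm O_a\times\mathrm O_{N-a})=\pm(\mathrm{SO}_a\times\mathrm{SO}_{N-a})$. As $K$ is connected, $(G/K)^F=G^F/K^F$. Apply Lemma 2.1. ∎

The exclusion is necessary. For $\mathrm{SO}_6\times\mathrm{SO}_3\subset\mathrm{SO}_9$, the class $(5,3,1)$ meets $K$ in the single class $(5,1)+(3)$. The cuspidal local system is trivial there, since $\psi(a_1a_5)=1$. Its characteristic function is thus orthogonal to all uniform functions but not to $\pi$.

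## 3. Cells

From now on $G=\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$, with $N\ge3$ in the orthogonal case. Let $W_n$ be the group of signed permutations.

### Unipotent characters

A family of unipotent characters is indexed by a special symbol
$$Z=\binom{a_1>a_2>\cdots}{b_1>b_2>\cdots},\qquad a_1\ge b_1\ge a_2\ge\cdots.$$
For $\mathrm{Sp}_{2n}$ and $\mathrm{SO}_{2n+1}$ the rows have lengths $m+1$ and $m$ (*odd type*). For $\mathrm{SO}^\varepsilon_{2n}$ both have length $m$ (*even type*).

Let $z_1>z_2>\cdots$ be the *singles*, the entries that occur only once. There are $2\delta+1$ of them in odd type and $2\delta$ in even type. For a set $S$ of their indices, let $Z_S$ be obtained by moving each $z_i$ with $i\in S$ to the other row.

Call $S$ *balanced* if it has equally many odd and even elements, and let $\mathcal B$ be the set of balanced sets. For $S\in\mathcal B$, subtracting staircases from the rows of $Z_S$ gives a bipartition $(\alpha_S;\beta_S)$. Let $R_S$ be the average of $\chi^{(\alpha_S;\beta_S)}(w)R^1_{T_w}$ over $w\in W_n$. In even type, average only over those $w$ whose cycle signs have product $\varepsilon$.

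The family $\mathcal F$ consists of characters $\rho_M$ with symbol $Z_M$. Here $|M|$ is odd for $\mathrm{SO}^-_{2n}$ and even otherwise. In even type, $M$ and its complement give the same character. Lusztig's theorem [L1, Ch. 4], in the form of [Pan, §3], is
$$R_S=2^{-\delta}\sum_M(-1)^{|M\cap S|}\rho_M,\tag{3}$$
summed over all $M$ of the prescribed parity.

A *degenerate* symbol (even type, $\delta=0$) is an exception. It gives two uniform characters, or one in rank zero, and we treat each as its own family.

Let $\mathcal L_1$ consist of the unions of the pairs $\{2i-1,2i\}$, and $\mathcal L_2$ of the unions of the pairs $\{2i,2i+1\}$, for $1\le i\le\delta$. In even type, read $2\delta+1$ as $1$. Writing $+$ for symmetric difference, define the cells
$$C_i(\rho_M)=\{\rho_{M+S}:S\in\mathcal L_i\}.$$

**Lemma 3.1** (Lusztig; Pan [Pan, §4]). The sum over each cell is uniform, and $C_1(\rho)\cap C_2(\rho)=\{\rho\}$.

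*Proof.* The even sets meeting every member of $\mathcal L_i$ evenly are exactly the members of $\mathcal L_i$. So (3) gives
$$\sum_{S\in\mathcal L_i}(-1)^{|M\cap S|}R_S=\sum_{S\in\mathcal L_i}\rho_{M+S}.\tag{4}$$
Also, $\mathcal L_1\cap\mathcal L_2$ contains only the empty set and, in even type, the full set. ∎

### All characters

Let $\tilde G=G\cdot\mathbb G_m\subset\mathrm{GL}(V)$, a group with connected centre. Each $\chi\in\operatorname{Irr}(G^F)$ lies under some $\tilde\chi\in\operatorname{Irr}(\tilde G^F)$. The restriction of $\tilde\chi$ is the sum of the $r_\chi\le2$ conjugates of $\chi$ [L4]. We write $\langle\tilde\chi,f\rangle$ for the scalar product on $G^F$. It equals $r_\chi\langle\chi,f\rangle$ when $f$ is $\tilde G^F$-invariant.

Jordan decomposition [L1, 4.23] attaches to $\tilde\chi$ a semisimple element $\tilde s$, with image $s$ in the dual group $G^*$, and a unipotent character $\bigotimes_o\psi_o$ of $C^*=C_{G^*}(s)^\circ$. Here $o$ runs over the orbits of eigenvalues under $\xi\mapsto\xi^q$ and $\xi\mapsto\xi^{-1}$. The decomposition matches Deligne–Lusztig characters up to the sign $\sigma(G^*)\sigma(C^*)$.

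For $o=\pm1$, the character $\psi_o=\rho_{M_o}$ has a symbol $\Lambda_o$ and a family $\mathcal F_o$.

For $o\ne\pm1$, write $|o|=2d$. For $\xi\in o$, define signs $e_o$ and $\zeta_o$ by
$$\xi^{q^d}=\xi^{e_o},\qquad \zeta_o=\xi^{(q^d-e_o)/2}.$$
The factor of $C^*$ is linear if $e_o=1$ and unitary if $e_o=-1$. For some partition $\nu_o$, the character $\psi_o$ is a sign times the average of $\chi^{\nu_o}(w)R^1_{T_w}$. Let $\epsilon_\chi$ be the product of these signs and $\sigma(G^*)\sigma(C^*)$.

A pair $(T,\lambda)$ in this series gives elements $w_o$ of hyperoctahedral groups ($o=\pm1$) and symmetric groups ($o\neq\pm1$). We use the characteristic maps of [Mac]. Thus $\chi^\nu\mapsto s_\nu$ and $\chi^{(\alpha;\beta)}\mapsto s_\alpha(x)s_\beta(y)$, and a signed cycle of length $k$ and sign $e$ has power sum $p_k(x)+ep_k(y)$.

Say that a class function $f$ *has series* $P=(P_0;P_o)$ if
$$\langle R_T^\lambda,f\rangle=P_0\prod_o\varphi_o(w_o),$$
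where $P_0$ is a scalar and the class functions $\varphi_o$, taken over all ranks, have total characteristic $P_o$. Let $P_o[\nu]$ and $P_{\pm1}[S]$ be the coefficients of $s_\nu$ and $s_{\alpha_S}(x)s_{\beta_S}(y)$. Put
$$[\chi,P]=\epsilon_\chi P_0\prod_{o\ne\pm1}P_o[\nu_o],\qquad 
P_{\pm1}(\mathcal S)=\sum_{S\in\mathcal S}(-1)^{|M_{\pm1}\cap S|}P_{\pm1}[S].$$

Let $U_{ij}(\tilde\chi)$ be the sum of the characters obtained from $\tilde\chi$ by letting $(\psi_1,\psi_{-1})$ run through $C_i(\psi_1)\times C_j(\psi_{-1})$. It is uniform by Lemma 3.1.

**Lemma 3.2.** If $f$ has series $P$, then
$$\langle U_{ij}(\tilde\chi),f\rangle=[\chi,P]\,P_1(\mathcal L_i)\,P_{-1}(\mathcal L_j).\tag{5}$$
If $f$ is also uniform, then
$$\langle\tilde\chi,f\rangle=[\chi,P]\prod_{o=\pm1}|\mathcal F_o|^{-1/2}P_o(\mathcal B).\tag{6}$$

*Proof.* Work one factor at a time. In odd type, $R_S$ contributes $P_o[S]$, so (5) follows from (4).

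In nondegenerate even type, $R_S$ contributes $P_o[S]+\varepsilon P_o[S^c]$. Moreover $(-1)^{|M\cap S^c|}=\varepsilon(-1)^{|M\cap S|}$. The resulting factor $2$ cancels the double counting in (4).

In the degenerate case, the two characters contribute equally because $\varphi_o$ is $W_n$-invariant. Each contributes $P_o[\emptyset]$.

For (6), replace $\tilde\chi$ by its uniform projection. This is allowed because induction to $\tilde G^F$ preserves uniform functions. The projection is read off from (3), since the $R_S$ are orthonormal (taken modulo complements in even type). ∎

## 4. The uniform projections

Normalize $c$ to be $1$ or a nonsquare, and set $\varepsilon_c=1$ or $-1$ accordingly. Let $\Pi$ be the permutation character of $\mathcal X^F$.

When $c=\eta=1$, identify $J$ with $V_+=\ker(J-1)$ and refine $\Pi$ to
$$\Pi=\sum_a t^{a-N/2}\pi_a,$$
where $\pi_a$ is the permutation character on nondegenerate $a$-spaces. If $V$ is orthogonal and $a$ is even, write $\pi_a=\pi_a^++\pi_a^-$ according to the Witt type of $V_+$. Put
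$$D=\sum_{a\text{ even}}t^{a-N/2}D_a,\qquad D_a=\pi_a^+-\pi_a^-.$$
Both $\Pi$ and $D$ are $\tilde G^F$-invariant.

Write
$$\Omega=\prod_{i,j}(1-x_iy_j)^{-1},\qquad H_x(v)=\prod_i(1-vx_i)^{-1},\qquad E_x(v)=\prod_i(1+vx_i).$$
Put $\zeta=(-1)^{(q-1)/2}$ and, for $|o|=2d$, put $\iota=(-1)^{d-1}$. Define
$$\mathsf A=\begin{cases}H_x(t)H_x(t^{-1})&\text{if }\eta=1,\ c=1,\\ H_x(1)H_x(-1)&\text{if }\eta=1,\ \varepsilon_c=-1,\\ H_x(1)H_y(\varepsilon_c)&\text{if }\eta=-1.\end{cases}$$
Define $\mathsf B_o$ by the following table, and put $\mathsf B_o=1$ in the cases not listed.

| Case | $\mathsf B_1$ | $\mathsf B_{-1}$ | $\mathsf B_o$, $o\ne\pm1$ |
|---|---|---|---|
| Sp, $\eta=-1$ | $E_y(1)^2$ | $E_x(\zeta)E_y(1)$ | $E_x(\iota e_o)E_x(\iota e_o\zeta_o)$ |
| SO, $N$ odd, $\eta=1$ | $E_x(1)E_y(1)$ | $E_y(1)E_y(\zeta)$ | $E_x(\iota e_o)E_x(\iota\zeta_o)$ |
| SO, $N$ even, $\eta=1$ | $E_x(1)^2$ | $E_x(1)E_y(\zeta)$ | $E_x(\iota)E_x(\iota\zeta_o)$ |

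For $N$ odd only $c=\eta=1$ occurs. In that case put $P_0=t^{1/2}+t^{-1/2}$ and $Q_0=t^{-1/2}$. For $N$ even put $P_0=Q_0=1$. Let $\mathrm{odd}(\alpha)=\alpha_1-\alpha_2+\cdots$ be the number of odd columns of $\alpha$.

**Proposition 4.1.** The function $\Pi$ has series
$$P_1=\Omega\,\mathsf A\,\mathsf B_1,\qquad P_{-1}=\Omega\,\mathsf B_{-1},\qquad P_o=\mathsf B_o\sum_\mu e_o^{|\mu|}s_{2\mu}.$$
The function $D$ has series
$$Q_1=\sum_{\alpha,\beta}t^{\mathrm{odd}(\beta)-\mathrm{odd}(\alpha)}s_\alpha(x)s_\beta(y),\quad 
Q_{-1}=\sum_{\mu,\nu}s_{(2\mu)'}(x)s_{(2\nu)'}(y),\quad Q_o=\sum_\mu s_{(2\mu)'}.$$

For $c=1$, the series $P_1$ is an analogue of the coherent continuation formulas for real classical groups [McG, BMSZ].

*Proof.* We evaluate (1) cycle by cycle, as Henderson does in type $A$.

**Cycles and blocks.** The nonzero weights of $T$ on $V$ split into *cycles*, the orbits of $\langle F,-1\rangle$. A cycle has $2k$ elements and a sign $e$, defined by $F^k\omega=e\omega$. Its summand of $V^F$ is a quadratic étale algebra over $\mathbb F_{q^k}$, with form $\mathrm{Tr}(\beta v\bar w)$. The algebra is a field exactly when $e=-1$. The factor of $T^F$ is its norm-one group.

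The character $\lambda$ assigns an eigenvalue $\xi_\omega$ to each weight. On the factor belonging to a cycle, $\lambda(-1)=\xi_\omega^{(q^k-e)/2}$.

An element $J\in\mathcal X^F$ normalizing $T$ induces an involution $j$ of the weights, commuting with $F$ and $-1$. It decomposes into blocks of four kinds.

(a) *One cycle, with $j=1$.* Then $J$ lies in the algebra, with $J^2=c$ and $\bar J=\eta J$. There are $1+\varepsilon_c^k$ solutions if $\eta=1$, and $1+e\varepsilon_c^k$ if $\eta=-1$. The torus fixes each.

(b) *One cycle, with $j=-1$.* Then $Jv=\gamma\bar v$ with $\gamma\bar\gamma=c$. The condition $J^*=\eta J$ holds exactly in the three cases of the table. The torus multiplies $\gamma$ by squares, so there are two orbits, each with stabilizer $\{\pm1\}$.

(c$_\pm$) *One cycle, with $e=1$, $k=2l$ and $j=\pm F^l$.*

(d) *Two cycles with the same $(k,e)$, exchanged in one of $2k$ ways.*

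In (c) and (d), $j$ acts freely on the pairs $\pm\omega$. The corresponding $J$ form one geometric $T$-orbit with connected stabilizer, hence one rational orbit.

**Signs and conditions.** The group $L_x^F$ is a product of the following groups:

* the torus factors of the blocks (a);
* $\mathrm{GL}_2(q^l)$ for (c$_+$), and $\mathrm U_2(q^l)$ for (c$_-$);
* $\mathrm{GL}_2(q^k)$ or $\mathrm U_2(q^k)$ for (d), according as $e=1$ or $-1$;
* the group Sp or SO of the sum of the blocks (b) and the zero weight space.

The torus of a cycle has $\sigma=-e$. Also $\sigma(\mathrm{Sp}_{2m})=\sigma(\mathrm{SO}_{2m+1})=(-1)^m$ and $\sigma(\mathrm{SO}^\varepsilon_{2m})=\varepsilon(-1)^m$. So the sign and the condition in (1) factor over blocks:

| Block | Condition | Sign |
|---|---|---|
| (a) | $\xi_\omega=1$ | $1$ |
| (b), Sp | $\lambda(-1)=1$ | $(-1)^{k-1}e$ |
| (b), SO, $N$ odd | $\lambda(-1)=e$ | $(-1)^{k-1}e$ |
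| (b), SO, $N$ even | $\lambda(-1)=1$ | $(-1)^{k-1}$ |
| (c$_\pm$) | $\xi_{j\omega}=\xi_\omega^{-1}$ | $\mp1$ |
| (d) | $\xi_{j\omega}=\xi_\omega^{-1}$ | $e$ |

For $N$ odd, the choice $J=\pm1$ on the zero weight line gives $P_0$.

**Summation.** We use the exponential formula. Suppose a cycle type has power sum $p$ and centralizer order $z$. Let $v_1$ and $v_2$ be the total weights of its one-cycle and two-cycle blocks. It then contributes $v_1p/z+v_2p^2/(2z^2)$ to $\log P_o$.

Let $o=\pm1$, so that $z=2k$. The blocks (c$_+$) and (c$_-$) cancel. The blocks (d) give
$$\sum_{k,e}\frac{e\,(p_k(x)+ep_k(y))^2}{4k}=\log\Omega.$$
The blocks (a) occur only for $o=1$, and give $\log\mathsf A$. The blocks (b) give $\log\mathsf B_{\pm1}$, since $\lambda(-1)=1$ for $o=1$ and $\lambda(-1)=e\zeta^k$ for $o=-1$.

Let $o\ne\pm1$. An $r$-cycle of $w_o$ has $z=r$, $k=rd$, $e=e_o^r$ and $\lambda(-1)=\zeta_o^r$. Exactly $r$ of the choices in (d) satisfy the condition. A block (c) requires $r$ even; exactly one then satisfies the condition, and it has sign $e_o^{r/2}$. Together these blocks give
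$$\sum_r e_o^r\,\frac{p_r^2+p_{2r}}{2r}=\log\sum_\mu e_o^{|\mu|}s_{2\mu},$$
by Littlewood's identity [Mac, I.5]. The blocks (b) give $\log\mathsf B_o$.

**The function $D$.** Each term is now multiplied by the type of $V_+$.

In a block (b), $V_+=\mathbb F_{q^k}v$ with $\gamma=v/\bar v$. The two orbits correspond to the two square classes of $v\bar v$. They give opposite discriminants, so they cancel.

Every other block contributes an even-dimensional summand of $V_+$. Hence $J=-1$ on the zero weight line, which gives $Q_0$. The type of a nonzero summand is the sign of its cycle of weights modulo $j$. This is $e$ for (a) with $J=1$, it is $\pm1$ for (c$_\pm$), and it is $e$ for (d).

So every block (c) now has sign $-1$, and every block (d) has sign $1$. In each set of variables they give
$$\exp\sum_r\frac{p_r^2-p_{2r}}{2r}=\sum_\mu s_{(2\mu)'}.$$
The blocks (a) have weight $et^k+t^{-k}$ and give $H_y(t)H_x(t^{-1})$. Pieri's rule gives $H(v)\sum_\mu s_{(2\mu)'}=\sum_\alpha v^{\mathrm{odd}(\alpha)}s_\alpha$, which yields $Q_1$. ∎

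By Lemma 2.1 and Proposition 2.2, $\Pi$ is uniform. We obtain:

**Theorem 4.2.** For every $\chi\in\operatorname{Irr}(G^F)$,
$$\langle\chi,\Pi\rangle=r_\chi^{-1}[\chi,P]\prod_{o=\pm1}|\mathcal F_o|^{-1/2}P_o(\mathcal B).$$

For $G=\mathrm{Sp}_{2n}$, this gives all multiplicities for the subgroups $\mathrm{GL}_n(q)$, $\mathrm U_n(q)$, $\mathrm{Sp}_n(q^2)$ and $\mathrm{Sp}_a(q)\times\mathrm{Sp}_{2n-a}(q)$.

## 5. Orthogonal Grassmannians

Let $G=\mathrm{SO}(V)$ and $c=\eta=1$. We must separate $\pi_a^+$ from $\pi_a^-$. Their difference is not uniform in general, so (6) does not apply.

We first record a consequence of Cauchy's determinant. Let $f,g$ be power series with constant term $1$, and let $(\alpha;\beta)$ have symbol with rows $(a_i)$ and $(b_j)$. In even type, the coefficient of $s_\alpha(x)s_\beta(y)$ in $\Omega\prod f(x_i)\prod g(y_j)$ is
$$\det\left([x^{a_i}y^{b_j}]\frac{f(x)g(y)}{1-xy}\right).\tag{7}$$
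In odd type it is
$$\det\left([x^{a_i}y^{b_j}]\frac{xf(x)g(y)}{1-xy}\ \Bigg|\ [x^{a_i}]f(x)\right).\tag{8}$$
To get (8), set $y_{m+1}=0$ in Cauchy's determinant and subtract the last column from the others.

Define
$$\phi(n)=\begin{cases}0&\text{if }n<0,\\1&\text{if }n=0,\\ \dfrac{t+1}{t-1}\,(t^n-t^{-n})&\text{if }n>0.\end{cases}$$
For a special symbol $Z$, put $\Delta_Z=\det(\phi(a_i-b_j))$, where in odd type we append $b_{m+1}=-\frac12$.

**Lemma 5.1.** Let $S$ be balanced. Suppose that $Z_S$ has $z_1$ in the top row and each pair $z_{2i},z_{2i+1}$ in different rows. Then $P_0P_1[S]=\Delta_Z$. For all other $S$ we have $P_1[S]=0$.

*Proof.* We have
$$\sum_{n\geq0}\phi(n)x^n=\frac{(1+x)^2}{(1-tx)(1-x/t)}.$$
In even type, (7) therefore gives $P_1[S]=\det(\phi(a-b))$, with $a$ and $b$ running over the two rows of $Z_S$.

In odd type, use (8) with $f=(1+x)/((1-tx)(1-x/t))$ and $g=1+y$. If there is a column $b=0$, add the last column to it. Since $P_0\cdot[x^a]f=\phi(a+\frac12)$, we get the same determinant for $P_0P_1[S]$, with $-\frac12$ appended as a bottom single.

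Put $v_z=(t^z,t^{-z})$. For a suitable alternating form on the plane, the $(a,b)$ entry is $\langle v_a,v_b\rangle$ if $a>b$, is $1$ if $a=b$, and is $0$ if $a<b$.

Let $d$ occur in both rows. Eliminate its row and column using the pivot $1$. Only the entries with $a>d>b$ change, and they become
$$\langle v_a,\ v_b-\langle v_d,v_b\rangle v_d\rangle.$$
So the new matrix has the same form, after applying one symplectic transvection to all $v_z$ with $z<d$. Neither this transvection nor the sign of the pivot position depends on $S$. We may therefore assume that all entries are singles, with nonzero vectors $v_z$ independent of $S$.

Let $h(z)$ be the number of top entries $\ge z$ minus the number of bottom entries $\ge z$.

* If $h(z)<0$, the columns $\ge z$ are linearly dependent.
* If $h(z)\ge3$, the rows $\ge z$ are linearly dependent, because their restriction to the columns $<z$ has rank at most $2$.

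So the determinant vanishes unless $0\le h\le2$ throughout. This is exactly the stated condition.

Under that condition, we claim that the determinant is $\prod_i\langle v_{z_{2i-1}},v_{z_{2i}}\rangle$. If $z_2$ is at the bottom, expand along the first column and use induction.

Otherwise $z_2$ is on top and $z_3$ is at the bottom. The determinant is then alternating and bilinear in $(v_{z_1},v_{z_2})$. So it is $\langle v_{z_1},v_{z_2}\rangle$ times its value at $(v,v_{z_3})$, where $\langle v,v_{z_3}\rangle=1$. Expanding that value along the first column gives the determinant for $z_3,z_4,\dots$ with $z_3$ on top. The claim follows by induction.

The product does not depend on $S$, so $P_0P_1[S]=P_0P_1[\emptyset]=\Delta_Z$. ∎

**Lemma 5.2.** If $S$ is balanced and $S\notin\mathcal L_1$, then $P_{-1}[S]=0$. If $S\in\mathcal L_1$, then
$$P_{-1}[S]=P_{-1}[\emptyset]\prod_{\{2i-1,2i\}\subset S}\zeta^{z_{2i-1}-z_{2i}}.$$

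*Proof.* By (7) and (8), $P_{-1}[S]$ is a minor of a fixed tridiagonal matrix, with entries $1$ for $a=b+1$ and $\zeta$ for $a=b-1$. In odd type, label the last column $b=-1$. Its only possible nonzero entry is in row $a=0$, so column operations bring that row to the stated form.

Let $(a_i)$ and $(b_i)$ be the rows of $Z_S$. If $a_i\ne b_i$, the submatrix is block triangular, with its $(i,i)$ entry as one diagonal block. So the minor is the product of these entries and a factor depending only on the indices and values with $a_i=b_i$.

In particular, it vanishes unless $|a_i-b_i|\le1$ for all $i$. Reading the symbol from its largest entry, this says that $z_{2i-1}$ and $z_{2i}$ lie in different rows, and that every integer between them occurs in both rows.

The first condition means $S\in\mathcal L_1$, and the second does not depend on $S$. Exchanging such a pair replaces $z_{2i-1}-z_{2i}$ factors $1$ by factors $\zeta$. ∎

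Call $\chi$ and $\tilde\chi$ *admissible* if both of the following hold.

1. In $\Lambda_1$, each pair of singles $z_{2i},z_{2i+1}$ lies in different rows.
2. In $\Lambda_{-1}$, the singles $z_{2i-1},z_{2i}$ lie in different rows exactly when $\zeta^{z_{2i-1}-z_{2i}}=1$.

Here, as in Lemma 5.1, indices are not read cyclically.

**Theorem 5.3.** If $\chi\in\operatorname{Irr}(G^F)$ is not admissible, it occurs in no $\pi_a$. If $\chi$ is admissible and $a$ is even, then $\langle\chi,\pi_a^\pm\rangle$ is the coefficient of $t^{a-N/2}$ in
$$\frac1{2r_\chi}\Big([\chi,P]\,P_1(\mathcal L_1)P_{-1}(\mathcal L_2)\ \pm\ [\chi,Q]\,Q_1(\mathcal L_1)Q_{-1}(\mathcal L_2)\Big).$$

*Proof.* Two consecutive singles lie in different rows of $Z_M$ exactly when $M$ contains an even number of their indices. By Lemmas 5.1 and 5.2,
$$P_0P_1(\mathcal L_2)=\Delta_Z\prod_i\big(1+(-1)^{|M_1\cap\{2i,2i+1\}|}\big),$$
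$$P_{-1}(\mathcal L_1)=P_{-1}[\emptyset]\prod_i\big(1+(-1)^{|M_{-1}\cap\{2i-1,2i\}|}\zeta^{z_{2i-1}-z_{2i}}\big).$$
The first line refers to the family of $\Lambda_1$ and the second to that of $\Lambda_{-1}$.

Suppose that $\chi$ is not admissible. Then one of these products vanishes, so (5) gives $\langle U_{21}(\tilde\chi),\Pi\rangle=0$. Both $U_{21}(\tilde\chi)$ and each $\pi_a$ are actual characters. By positivity, $\tilde\chi$ is orthogonal to every $\pi_a$ and every $\pi_a^\pm$. In particular it is orthogonal to $D$.

Suppose that $\chi$ is admissible. The admissible members of $\mathcal F_1\times\mathcal F_{-1}$ form exactly $C_2(\psi_1)\times C_1(\psi_{-1})$. By Lemma 3.1, $\tilde\chi$ is the only admissible constituent of $U_{12}(\tilde\chi)$. Hence, for $f=\Pi$ and for $f=D$,
$$r_\chi\langle\chi,f\rangle=\langle U_{12}(\tilde\chi),f\rangle.$$
Now apply (5) and $\pi_a^\pm=\frac12(\pi_a\pm D_a)$. ∎

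## 6. The remaining cases of Theorem B

### Connected stabilizers

Let $a$ be even with $0<a<N$. Let $\varpi^\pm$ be the permutation character on the cosets of $\mathrm{SO}(V_+)^F\times\mathrm{SO}(V_+^\perp)^F$, where $V_+$ has dimension $a$ and type $\pm$.

Asai's twisting operator is defined by $(\mathrm{Sh}f)(g)=f(hgh^{-1})$, where $g=h^{-1}F(h)$. It is an isometry, and it commutes with restriction from $\tilde G^F$ to $G^F$.

We use the following theorem of Asai and Shoji [As, Sh], in this subsection only. Define $R_S$ by (3) for every set $S$ of even size. Let $v(S)$ be half the difference between the numbers of its odd and even elements. Then the almost character of $\tilde G^F$ corresponding to $R_S\otimes R_{S'}\otimes\bigotimes_{o\ne\pm1}\psi_o$ is an eigenvector of $\mathrm{Sh}$, with eigenvalue $(-1)^{v(S)+v(S')}$.

So $\mathrm{Sh}\,\tilde\chi=\mathrm{Sh}^{-1}\tilde\chi$ is an explicit combination of the characters in the family of $\tilde\chi$.

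**Proposition 6.1.** The sum $\varpi^++\varpi^-$ is uniform, and
$$2r_\chi\langle\chi,\varpi^\pm\rangle=\langle\tilde\chi,\varpi^++\varpi^-\rangle\pm\langle\tilde\chi+\mathrm{Sh}\,\tilde\chi,\ D_a\rangle.$$
The first term is given by (1) and (2), and the second by Theorem 5.3.

*Proof.* Let $K$ be the stabilizer of a subspace of type $+$. The group $K/K^\circ=\{1,\tau\}$ acts on the right of $G/K^\circ$. Put
$$f_{\gamma,\gamma'}(g)=\#\{x\in G/K^\circ:F(x)=x\gamma,\ gx=x\gamma'\}.$$
Then $\varpi^+=f_{1,1}$ and $\varpi^-=f_{\tau,1}$, and
$$2D_a=f_{1,1}+f_{1,\tau}-f_{\tau,1}-f_{\tau,\tau}.$$
The substitution $x=hy$ gives $\mathrm{Sh}f_{\gamma,\gamma'}=f_{\gamma\gamma',\gamma'}$. Therefore
$$\varpi^+-\varpi^-=D_a+\mathrm{Sh}\,D_a.$$

The value of $\varpi^++\varpi^-$ at $su$ is twice the number of rational $J\in(G/K)^{su}$ with $s\in K_J^\circ$. This condition says $\det(s|V_+)=1$, which is locally constant on $(G/K)^s$. So the sum is uniform by Lemma 2.1 and Proposition 2.2. ∎

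### Eigenspaces exchanged by Frobenius

The last rational form has $N=2a$, with $a$ even, $\eta=1$ and $c$ a nonsquare. Since $K$ has two components, $\mathcal X^F$ has two $G^F$-orbits.

The stabilizer of $J$ in $\mathrm O(V)^F$ is an orthogonal group over $\mathbb F_{q^2}$. Its elements have determinant $1$ over $\mathbb F_q$. So any $g\in\mathrm O(V)^F\setminus G^F$ exchanges the two orbits.

Let $\pi'$ be the permutation character on the cosets of either $K^F$ or $(K^\circ)^F$, and let $\pi''$ be its conjugate by $g$.

**Proposition 6.2.** The sum $\pi'+\pi''$ is uniform. If $\Lambda_1$ or $\Lambda_{-1}$ is nondegenerate, then
$$\langle\chi,\pi'\rangle=\tfrac12\langle\chi,\pi'+\pi''\rangle.$$
Otherwise $\tilde\chi$ is uniform, and $\langle\chi,\pi'\rangle=r_\chi^{-1}\langle\tilde\chi,\pi'\rangle$ is given by (1).

*Proof.* For $K$, uniformity follows from Proposition 2.2. For $K^\circ$, it follows as in Proposition 6.1.

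As $a$ is even, $-1\in K^\circ$. So the map $\mathbb G_mK^\circ\to\tilde G/G$ has connected kernel and is surjective on rational points. It follows that $\pi'$ is $\tilde G^F$-invariant. If both symbols are degenerate, all $\psi_o$ are uniform, which gives the last assertion.

Otherwise, represent the automorphism dual to $g$ by a reflection in an eigenspace of $s$ that carries a nondegenerate symbol. This reflection fixes $s$ and every $\psi_o$. It multiplies $\tilde s$ by an element of the kernel of $\tilde G^*\to G^*$.

An irreducible character of $\tilde G^F$ is determined by its uniform projection, since it is the only common constituent of its $U_{11}$ and $U_{22}$. Thus $\tilde\chi^g$ is $\tilde\chi$ times a linear character trivial on $G^F$. Hence $\langle\tilde\chi,\pi'\rangle=\langle\tilde\chi,\pi''\rangle$. ∎

This completes the proof of Theorem B.

## 7. Closed formulas

Let $\rho$ be a unipotent character of $\mathrm{SO}(V)^F$, with symbol $\Lambda$ in the family of $Z$. If $N$ is odd, append $b_{m+1}=z_{2\delta+2}=-\frac12$ to $Z$. Put
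$$x_j=\sum_{i:\ z_{2j-1}\ge a_i>b_i\ge z_{2j}}(-1)^i(a_i-b_i),$$
with $x_{\delta+1}=0$ if $N$ is even. Put $\eta_j=1$ if $z_{2j-1}$ and $z_{2j}$ lie in different rows of $\Lambda$, and $\eta_j=-1$ otherwise.

**Corollary 7.1.** If $\rho$ is admissible, then
$$\langle\rho,\Pi\rangle=\Delta_Z,\qquad 
\langle\rho,D\rangle=t^{x_{\delta+1}}\prod_{j=1}^{\delta}\big(t^{x_j}+\eta_jt^{-x_j}\big).$$
Otherwise both are zero.

*Proof.* By Lemma 5.1, only $S=\emptyset$ contributes to $P_0P_1(\mathcal L_1)$. This gives the first formula.

The exponent of $t$ in $Q_0Q_1[S]$ is $\sum_i(-1)^i(a_i-b_i)$, evaluated on the extended symbol $Z_S$. Exchanging the $j$-th pair of singles replaces $x_j$ by $-x_j$. Summing over $S\in\mathcal L_1$ gives the second formula. ∎

**Example.** Take $N=5$ and $Z=\binom{2\ 0}{1}$. The admissible symbols are $Z$ and $\binom{2\ 1}{0}$. For them,
$$\langle\rho,\Pi\rangle=(t^{1/2}+t^{-1/2})^3,\qquad \langle\rho,D\rangle=t^{-1/2}\pm t^{3/2}.$$
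So $\pi_4^+$ contains exactly one member of this four-element family, and is not uniform.

For $q=3$, Theorem 5.3 gives the following constituent degrees for $\pi_2^-$ and $\pi_2^+$:
$$270=1+6+15+24+2\cdot20+60+60+64,$$
$$540=1+2\cdot15+15+2\cdot24+2\cdot20+60+2\cdot60+64+81+81.$$
The totals agree with the numbers of anisotropic and hyperbolic planes in $\mathbb F_3^5$.

**Corollary 7.2.** Every unipotent character of $\mathrm{Sp}_{2n}(q)$ occurs exactly once in $\operatorname{Ind}_{\mathrm U_n(q)}^{\mathrm{Sp}_{2n}(q)}1$.

*Proof.* Here $P_1=\Omega H_x(1)E_y(1)$, since $H_y(-1)E_y(1)=1$. Let $(a_i)$ and $(b_i)$ be the rows of $Z_S$. By Pieri's rules, $P_1[S]$ counts the sequences $(l_i)$ with
$$a_{i+1}\le l_i<a_i,\qquad l_i\in\{b_i,b_i-1\}.$$
There are none unless $Z_S$ is special, that is, unless $S=\emptyset$. In that case there are two choices for each bottom single and one for each other $b_i$. So $P_1(\mathcal B)=2^\delta=|\mathcal F|^{1/2}$, and Theorem 4.2 applies. ∎

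Finally, we settle the non-unipotent case left open in [Zh].

**Corollary 7.3.** An irreducible character of $\mathrm{Sp}_{4n}(q)$ has a nonzero $\mathrm{Sp}_{2n}(q^2)$-fixed vector if and only if:

* $\Lambda_{-1}$ is degenerate (possibly of rank zero);
* every $\nu_o$ has only even parts; and
* $\Lambda_1$ has even rank $2k$ and labels a unipotent character of $\mathrm{Sp}_{4k}(q)$ with a nonzero $\mathrm{Sp}_{2k}(q^2)$-fixed vector. These are listed in [Zh].

*Proof.* Here $P_{-1}=\sum_\alpha s_\alpha(x)s_\alpha(y)$ and $P_o=\sum_\mu\pm s_{2\mu}$, which give the first two conditions. The series $P_1$ has terms only in even degrees. Its factor in Theorem 4.2 is the multiplicity of the unipotent character with symbol $\Lambda_1$ for the smaller pair. ∎
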